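\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Convex cuts and the Minkowski inequality]{Convex cuts, dihedral edges, and the Minkowski inequality for mean convex spheres in Cartan--Hadamard $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

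\begin{document}

\begin{abstract}
We prove that every mean convex sphere $\Sigma$ in a Cartan--Hadamard $3$-manifold with sectional curvature at most $a\le 0$ satisfies
\[
\Big(\int_\Sigma H\Big)^2\ge 16\pi|\Sigma|-2a|\Sigma|^2,
\]
with equality only if $\Sigma$ bounds a Euclidean ball. Ghomi and Spruck proved this for convex surfaces. For mean convex spheres, it was recently proved by Li and Li when the ambient space is $\R^3$.

The proof uses no curvature flow. We shrink the enclosed domain by a sequence of small convex cuts, and use the Gauss--Bonnet theorem to show that the limit of this process always admits one more cut.

As an application, we obtain the same inequality for outward minimizing surfaces of any genus. We also obtain the sharp lower bound for $\int H_+$ in terms of volume, for all bounded smooth domains in Cartan--Hadamard $3$-manifolds.
\end{abstract}

\maketitle
\tableofcontents

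\section{Introduction}

Let $\Omega$ be a compact smooth domain in a Riemannian $3$-manifold $(N,g)$, and let $\Sigma=\partial\Omega$. We write $\kappa_1,\kappa_2$ for the principal curvatures with respect to the outward unit normal $\nu$, and set $H=\kappa_1+\kappa_2$ and $K=\kappa_1\kappa_2$. The unit sphere in $\R^3$ has $H=2$.

\begin{definition}
The area and the total mean curvature of $\Omega$ are
\[
A(\Omega)=|\Sigma|,\qquad M(\Omega)=\int_\Sigma H .
\]
We call $\Sigma$ \emph{mean convex} if $H\ge0$.
\end{definition}

Minkowski \cite{Min03} proved that convex bodies in $\R^3$ satisfy
\begin{equation}\label{eq:Mink}
M(\Omega)^2\ge 16\pi A(\Omega).
\end{equation}
This inequality has been extended in two directions.

The first weakens convexity. Guan--Li \cite{GL09} proved \eqref{eq:Mink} for star-shaped mean convex domains. Huisken proved it for outward minimizing domains; see Freire--Schwartz \cite{FS14} and Agostiniani--Fogagnolo--Mazzieri \cite{AFM22}. Very recently Li--Li \cite{LL26a} proved it for spheres with $H>0$. The case of all mean convex surfaces in $\R^3$ was settled by Li--Li \cite{LL26b}, Fogagnolo--Mazzieri \cite{FM26} and Luo--Wei \cite{LW26}. The last two papers build on work of Topping \cite{Top26}.

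The second direction replaces $\R^3$ by a Cartan--Hadamard manifold, that is, a complete simply connected manifold of nonpositive sectional curvature. Ghomi--Spruck \cite{GS23} showed that a smooth strictly convex surface in a Cartan--Hadamard $3$-manifold with $\sec\le a\le0$ satisfies
\begin{equation}\label{eq:GS}
M(\Omega)^2\ge 16\pi A(\Omega)-2aA(\Omega)^2,
\end{equation}
with equality only if $\Omega$ is isometric to a Euclidean ball. Hong \cite{Hon26} obtained a version involving the enclosed volume, again for convex surfaces.

It is natural to ask whether the two directions can be combined. The existing methods do not do this. The recent Euclidean proofs rely on support functions, Crofton's formula or dilations. As for flows, a variation with outward normal speed $V$ gives
\begin{equation}\label{eq:variation}
\dot A=\int_\Sigma HV,\qquad \dot M=\int_\Sigma\big(2K-\Ric(\nu,\nu)\big)V .
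\end{equation}
In nonpositive curvature the Ricci term has the useful sign only where the surface moves inward. Inverse mean curvature flow moves outward everywhere, and the harmonic mean curvature flow of \cite{GS23} moves outward at saddle points. Inequalities for star-shaped surfaces are known in model spaces such as hyperbolic space \cite{BHW16}. In a general Cartan--Hadamard manifold, to our knowledge, even \eqref{eq:Mink} was open for star-shaped mean convex surfaces and for outward minimizing surfaces.

\subsection{Mean convex spheres}

Our first result replaces convexity in \eqref{eq:GS} by mean convexity.

\begin{theorem}\label{thm:sphere}
Let $N$ be a Cartan--Hadamard $3$-manifold with $\sec\le a\le 0$, and let $\Sigma\subset N$ be a smooth embedded mean convex sphere. Then
\[
\Big(\int_\Sigma H\Big)^2\ge16\pi|\Sigma|-2a|\Sigma|^2 .
\]
Equality holds if and only if $\Sigma$ bounds a domain isometric to a round ball in $\R^3$.
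\end{theorem}

The inequality is a special case of the next statement, which involves only the geometry inside the surface.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a compact connected oriented Riemannian $3$-manifold with $\sec\le a\le0$ and nonempty smooth mean convex boundary $\Sigma$. Then
\[
\Big(\int_\Sigma H\Big)^2\ge 8\pi\chi(\Sigma)|\Sigma|-2a|\Sigma|^2 .
\]
\end{theorem}

We describe the proof when $a=0$ and $\Sigma$ is a sphere. Suppose that the deficit $M-\sqrt{16\pi A}$ is negative, and put $c=\sqrt{4\pi/A}$. The Gauss--Bonnet theorem gives
\begin{equation}\label{eq:idea}
\int_\Sigma(2K-cH)\ge 8\pi-cM>0 .
\end{equation}
So there is a strictly convex point where $2K>cH$. By \eqref{eq:variation}, pushing the surface inward near this point lowers the deficit. If we could continue until the area vanished, we would reach the contradiction $M<0$. The use of Gauss--Bonnet to locate a highly curved point of an extremal domain goes back to Kleiner \cite{Kle92}, and a similar argument with the Gauss map is due to Almgren \cite{Alm86}. The ratio $K/H$ is the speed of the flow in \cite{GS23}.

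The difficulty is that the process may converge to a singular set of positive area. We therefore work with sets of positive reach, and we shrink them by cutting off small caps with convex surfaces. The limit may have edges, and all of the positive curvature in \eqref{eq:idea} may lie on edges between saddle-shaped faces. Cutting such an edge also removes part of the two faces, and the integrand that measures the effect of the cut has no sign.

We deal with this by cutting perpendicularly to the bisecting normal. Suppose that the normals at the edge fill an angle $2\vartheta$, and that the edge has curvature $k$ with respect to the bisecting normal. Per unit length, the edge contributes $4k\sin\vartheta-2c\vartheta$ to the integral in \eqref{eq:idea}. We show that the uncontrolled terms from the two faces cancel, and that the cut lowers $M-cA$ when
\[
k\,\vartheta\sin\vartheta>c\,(1-\cos\vartheta).
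\]
Since $\vartheta^2/2\ge1-\cos\vartheta$, this holds at every edge whose contribution is positive.

\subsection{Domains of arbitrary topology}

For a compact smooth domain $\Omega$ in a Cartan--Hadamard manifold, let
\[
A^*(\Omega)=\inf\{|\partial E| : E\supset\Omega\text{ is a compact smooth domain}\}.
\]
We call $\Omega$ \emph{outward minimizing} if $A^*(\Omega)=A(\Omega)$. Such domains are mean convex. We write $H_+=\max\{H,0\}$.

\begin{theorem}\label{thm:hull}
Let $N$ be a Cartan--Hadamard $3$-manifold with $\sec\le a\le0$. Every compact smooth domain $\Omega\subset N$, connected or not, satisfies
\[
\Big(\int_{\partial\Omega}H_+\Big)^2\ge16\pi A^*(\Omega)-2aA^*(\Omega)^2 .
\]
In particular, \eqref{eq:GS} holds for all outward minimizing domains.
\end{theorem}

This extends the three-dimensional case of the theorems of Huisken and of \cite{AFM22} to nonpositive curvature. Kleiner's isoperimetric inequality \cite{Kle92} gives $A^*(\Omega)^3\ge36\pi\Vol(\Omega)^2$, so we obtain the following.

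\begin{corollary}
Every compact smooth domain $\Omega$ in a Cartan--Hadamard $3$-manifold satisfies
\[
\Big(\int_{\partial\Omega}H_+\Big)^3\ge384\pi^2\Vol(\Omega).
\]
The constant is attained by Euclidean balls.
\end{corollary}

One case of \eqref{eq:GS} is not decided here, namely that of mean convex surfaces of positive genus that are not outward minimizing.

\subsection{Organization of the paper}

Part I develops the cutting procedure. Section \ref{sec:cuts} shows that suitable cuts preserve a lower bound on the reach, and computes their effect on $M$ and $A$. Section \ref{sec:local} constructs cuts at faces and at edges. In Part II, Section \ref{sec:main} proves Theorems \ref{thm:sphere} and \ref{thm:main}, and Section \ref{sec:hull} proves Theorem \ref{thm:hull}. The appendix gives sources and short proofs for the standard facts that we use about sets of positive reach.

\section*{Part I. Cutting sets of positive reach}

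\section{Curvature integrals and convex cuts}\label{sec:cuts}

\subsection{Preliminaries}

In Part I, $N$ is a complete oriented Riemannian $3$-manifold, and $\Omega\subset N$ is a compact domain on which $\Ric\le0$. We write $\log_x$ for the local inverse of $\exp_x$.

There are constants $R_0,C_0>0$ with the following property. For $R\le R_0$, $x\in\Omega$, unit vectors $\nu,\nu'\in T_xN$ and $|v|\le R$, the function $q$ defined by
\[
d(\exp_xR\nu,\exp_xv)^2=R^2-2R\langle\nu,v\rangle+2R\,q(\nu,v)
\]
satisfies
\begin{equation}\label{eq:q}
0\le q(\nu,v)\le |v|^2/R,\qquad |q(\nu,v)-q(\nu',v)|\le C_0R\,|\nu-\nu'|\,|v|^2 .
\end{equation}
Indeed, $d(\exp_xw,\exp_xv)^2-|w-v|^2$ is smooth, and it vanishes together with its differential on $\{v=0\}$ and on $\{w=0\}$. We also take $R_0$ so small that balls of radius at most $10R_0$ meeting $\Omega$ are strongly convex, and that geodesics contained in them are minimizing. Fix $R\le R_0$ and put $\Lambda=2/R$.

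\begin{definition}
Let $Z\subset\Omega$ be compact. The \emph{normal cone} $\Nor_xZ$ at $x\in Z$ consists of the vectors $\nu\in T_xN$ with $\langle\nu,\log_xy\rangle\le o(d(x,y))$ as $y\to x$ in $Z$. The pairs $(x,\nu)$ with $\nu\in\Nor_xZ$ and $|\nu|=1$ form a subset $\Nor Z$ of the unit tangent bundle $SN$. We say that $Z$ has \emph{reach at least $R$} if the open ball $B(\exp_xR\nu,R)$ is disjoint from $Z$ for every $(x,\nu)\in\Nor Z$.
\end{definition}

For such a set we have
\begin{equation}\label{eq:reach}
\langle\nu,v\rangle\le q(\nu,v)\le|v|^2/R
\qquad\text{if }(x,\nu)\in\Nor Z,\ \exp_xv\in Z,\ |v|\le R .
\end{equation}
Every point at distance less than $R$ from $Z$ has a unique nearest point in $Z$, which depends continuously on it. The intersection of $Z$ with an open ball of radius at most $R$, or with a closed ball of radius less than $R$, is connected. To see this, project onto $Z$ the segment from a point of the intersection to the center. The projected path stays in the ball.

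Let $\varphi_0,\varphi_1,\varphi_2$ be the standard $2$-forms on $SN$ that restrict to $dA$, $H\,dA$ and $K\,dA$ on the lift $\{(x,\nu(x))\}$ of any oriented surface. For $D\subset N$, let $\Nor Z|_D$ be the part of $\Nor Z$ over $D$. The following facts are standard; see Appendix \ref{app}.

\begin{proposition}\label{prop:reach}
Let $Z\subset\Omega$ have reach at least $R$.
\begin{enumerate}
\item $\Nor Z$ is a closed oriented Lipschitz surface. At almost every $(x,\nu)$, its tangent plane has an oriented basis $(\cos\alpha_i\,e_i,\sin\alpha_i\,e_i)$, $i=1,2$, written in horizontal and vertical components. Here $e_1,e_2$ is an oriented orthonormal basis of $\nu^\perp$, and $-\pi/2<\alpha_1\le\alpha_2\le\pi/2$. The generalized principal curvatures $\kappa_i=\tan\alpha_i$ lie in $[-\Lambda,\infty]$. The forms $\varphi_0,\varphi_1,\varphi_2$ have densities
\[
\cos\alpha_1\cos\alpha_2,\qquad\sin(\alpha_1+\alpha_2),\qquad\sin\alpha_1\sin\alpha_2 .
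\]
\item For every $C^1$ vector field $Y$,
\[
\int_{\Nor Z}\langle Y,\nu\rangle\varphi_0=\int_Z\Div Y,
\qquad
\int_{\Nor Z}\big(\varphi_2+\sec(\nu^\perp)\varphi_0\big)=4\pi\chi(Z).
\]
\item A Hausdorff limit of sets $Z_j$ of reach at least $R$ has reach at least $R$. If the limit is $Z$, then $\Nor Z_j\to\Nor Z$ both in Hausdorff distance and as currents, and $Z_j$ is homotopy equivalent to $Z$ for large $j$.
\item For every Borel set $D$,
\[
\cH^2(\partial Z\cap D)\le\int_{\Nor Z|_D}\varphi_0\le C(\operatorname{diam}D)^2,
\]
where $C$ does not depend on $Z$ or $D$.
\item Let $(x,\nu)$ be as in \textup{(1)}. Let $S_0$ be a smooth surface through $x$ with normal $\nu$, principal directions $e_i$ and principal curvatures $k_i<\kappa_i$. Then the signed distance from $S_0$, restricted to $Z$, has a strict local maximum at $x$. Conversely, if $\langle\nu,\log_xy\rangle\le-\frac\mu2d(x,y)^2+o(d(x,y)^2)$ for $y\in Z$, then $\kappa_1\ge\mu$.
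\item Up to an $\cH^1$-null set, $\{x:\dim\Nor_xZ\ge2\}$ is covered by countably many $C^2$ curves.
\item If $f$ is smooth, $x\in Z$, $f(x)=0$ and $-\nabla f(x)\notin\Nor_xZ$, then
\[
\Nor_x(Z\cap\{f\le0\})=\Nor_xZ+[0,\infty)\nabla f(x).
\]
\end{enumerate}
\end{proposition}

We extend the area and the total mean curvature by
\[
A(Z)=\int_{\Nor Z}\varphi_0,\qquad M(Z)=\int_{\Nor Z}\varphi_1 .
\]
Both are continuous under the convergence in (3). Inequalities between $2$-forms on $\Nor Z$ refer to their densities and hold almost everywhere. We will often use two locality facts. A Lipschitz function has zero differential almost everywhere on a level set, and two Lipschitz surfaces have the same tangent plane almost everywhere on their intersection.

\subsection{Cutters}

\begin{definition}
Let $Z\subset\Omega$ have reach at least $R$, and let $\lambda>0$. Let $U$ be an open ball of radius less than $R/2$, and let $f$ be smooth near $\bar U$ with $|\nabla f|=1$. We call $(U,f)$ a \emph{$\lambda$-cutter} for $Z$ if the following hold.
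\begin{itemize}
\item[(C1)] The \emph{closed cap} $Z\cap\bar U\cap\{f\ge0\}$ lies in $U$, and $-\nabla f(x)\notin\Nor_xZ$ at each of its points.
\item[(C2)] The level sets of $f$ in $U$ have principal curvatures at least $\lambda$. Moreover, $\langle\nabla f(x),\log_xy\rangle\le-\frac\lambda4d(x,y)^2$ for all $x,y\in U$ with $f(y)\le f(x)$.
\end{itemize}
The \emph{cap} is $D=Z\cap U\cap\{f>0\}$, and the result of the cut is the compact set $Z'=Z\setminus D$.
\end{definition}

Condition (C2) holds for the signed distance from a surface whose principal curvatures at a point exceed $\lambda$, if $U$ is a small ball about that point. This follows from Taylor's formula and $\nabla^2f(v,v)\ge\lambda(|v|^2-\langle\nabla f,v\rangle^2)$.

We write $X=\nabla f$, and we define the angle $\theta\in[0,\pi]$ on $SN|_U$ by $\cos\theta=\langle X,\nu\rangle$. Since we will cut infinitely often, we need cuts that keep the same bound $R$ on the reach.

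\begin{lemma}\label{lem:reach}
Let $(U,f)$ be a $\lambda$-cutter for $Z$. Assume one of the following.
\begin{itemize}
\item[(i)] $Z\cap\bar U$ is geodesically convex.
\item[(ii)] $\lambda\ge16C_0R$, and $\cos\theta>-\lambda R/8$ on the part of $\Nor Z$ over the closed cap.
\end{itemize}
Then $Z'$ has reach at least $R$ and is homotopy equivalent to $Z$.
\end{lemma}

\begin{proof}
Let $(x,\nu)\in\Nor Z'$ and $B=B(\exp_xR\nu,R)$. We must show that $B\cap Z'=\emptyset$. We may assume that $x\in U$ and $f(x)=0$, since otherwise $Z'=Z$ near $x$. By Proposition \ref{prop:reach}(7), either $\nu=X$, or $\nu=s\nu_1+tX$ with $s,t\ge0$ and $(x,\nu_1)\in\Nor Z$.

We first show that $B\cap Z'\cap U=\emptyset$. Let $y\in Z'\cap U$ and $v=\log_xy$. If $\nu=X$, or if (i) holds, then $\langle\nu,v\rangle\le0$, so $y\notin B$. Otherwise, note that $|s-1|\le t$, so $|\nu-\nu_1|\le2t$. Also $s+t\langle X,\nu_1\rangle=\langle\nu,\nu_1\rangle\le1$, so (ii) gives $s-1\le t\lambda R/8$. By \eqref{eq:q}, \eqref{eq:reach} and (C2),
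\begin{align*}
\langle\nu,v\rangle-q(\nu,v)
&\le(s-1)q(\nu_1,v)+\big(q(\nu_1,v)-q(\nu,v)\big)-\tfrac14t\lambda|v|^2\\
&\le t|v|^2\big(\tfrac18\lambda+2C_0R-\tfrac14\lambda\big)\le0 .
\end{align*}
Again $y\notin B$.

It follows that $B\cap D$ is open and closed in the connected set $B\cap Z$. If $B\cap D$ is nonempty, then $B\cap Z\subset D$. If it is empty, then $B$ misses $Z\cap U$, so $\nu\in\Nor_xZ$, and hence $B$ misses $Z$. In both cases $B\cap Z'=\emptyset$.

The same argument applies to the cutters $(U,f-t)$ for $t\ge0$. The resulting sets depend continuously on $t$ in Hausdorff distance, because by (C1) the function $f|_Z$ has no local minimum in the closed cap. They equal $Z$ for large $t$. Proposition \ref{prop:reach}(3) now gives the homotopy equivalence.
\end{proof}

\subsection{The cutting formula}

Where $0<\theta<\pi$, write $X=\cos\theta\,\nu+\sin\theta\,\tau$, and complete $\tau$ to an oriented orthonormal basis $\tau,T$ of $\nu^\perp$. Then $T$ is tangent to the level set of $f$. Let $\psi=\langle dx,\tau\rangle\wedge\langle\nabla\nu,T\rangle$. On the lift of a smooth surface with second fundamental form $\II$, this form equals $\II(T,T)\,dA$. Its density on $\Nor Z$ is
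\[
\langle T,e_1\rangle^2\sin\alpha_1\cos\alpha_2+\langle T,e_2\rangle^2\cos\alpha_1\sin\alpha_2 .
\]
Therefore
\begin{equation}\label{eq:psi}
\psi\ge\mu\varphi_0\quad\text{wherever }\kappa_1\ge\mu .
\end{equation}
In particular $\psi\ge-\Lambda\varphi_0$. Let $b=\nabla^2f$, and let $K_f$ be the product of the principal curvatures of the level sets of $f$. For $0\le\theta<\pi$ put
\[
P(\theta)=1-\theta\cot\theta,\qquad Q(\theta)=\frac{\theta}{\sin\theta}-\cos\theta .
\]
We have $Q-P=(1+\cos\theta)(\frac\theta{\sin\theta}-1)$ and $P+Q=(1-\cos\theta)(1+\frac\theta{\sin\theta})$. Hence
\begin{equation}\label{eq:PQ}
0\le P\le Q,\qquad P+Q\ge2(1-\cos\theta),\qquad P\cos\theta+Q=\theta\sin\theta .
\end{equation}
The next proposition is an integrated Schl\"afli-type formula.

\begin{proposition}\label{prop:cut}
Let $(U,f)$ be a cutter for $Z$ such that $Z'$ has reach at least $R$. Then
\begin{align}
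A(Z)-A(Z')&=\int_D\Delta f+\int_{\Nor Z|_D}(1-\cos\theta)\varphi_0,\label{eq:cutA}\\
M(Z)-M(Z')&=\int_D\big(2K_f-\Ric(X,X)\big)+\int_{\Nor Z|_D}\big(P\psi+Q\,b(T,T)\varphi_0\big).\label{eq:cutM}
\end{align}
In particular $A(Z')\le A(Z)$.
\end{proposition}

\begin{proof}
Consider first a smooth surface on which $0<\theta<\pi$. Let $\tau'=\cos\theta\,\tau-\sin\theta\,\nu$, so that $\tau',T$ is an orthonormal basis of $X^\perp$. Differentiate $\cos\theta=\langle X,\nu\rangle$ along $\tau$, and $X=\cos\theta\,\nu+\sin\theta\,\tau$ along $T$. Since $b(X,\cdot)=0$, we get
\[
\tau(\theta)=\cos\theta\,b(\tau',\tau')-\II(\tau,\tau),\qquad
\sin\theta\,\Div\tau=b(T,T)-\cos\theta\,\II(T,T),
\]
where the divergence is taken on the surface. Hence
\[
\Div(\theta\tau)+H=\cos\theta\,\Delta f+P\,\II(T,T)+Q\,b(T,T).
\]
The vector $\theta\tau=\frac\theta{\sin\theta}(X-\cos\theta\,\nu)$ depends smoothly on $(x,\nu)$ for $\theta<\pi$. So does its flux $1$-form $\omega=\iota_{\theta\tau}\varphi_0$, and so do the forms $P\psi$ and $Q\,b(T,T)\varphi_0$. We have shown that
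\begin{equation}\label{eq:forms}
d\omega+\varphi_1=\cos\theta\,\Delta f\,\varphi_0+P\psi+Q\,b(T,T)\varphi_0
\end{equation}
on the tangent planes of lifts of smooth surfaces. By continuity, \eqref{eq:forms} holds on all the planes described in Proposition \ref{prop:reach}(1).

The current $\Nor Z-\Nor Z'$ is a cycle supported over the closed cap. By (C1) and Proposition \ref{prop:reach}(7), $\theta<\pi$ on its support. Integrate \eqref{eq:forms} over this cycle. The left side gives $M(Z)-M(Z')$. By Proposition \ref{prop:reach}(2) and Bochner's formula, the first term on the right gives
\[
\int_D\Div(\Delta f\,X)=\int_D\big((\Delta f)^2-|b|^2-\Ric(X,X)\big)=\int_D\big(2K_f-\Ric(X,X)\big).
\]
The other two terms vanish on the parts of $\Nor Z$ and $\Nor Z'$ over $\{f=0\}$. Indeed, $df=\sin\theta\,\langle dx,\tau\rangle$ vanishes on almost every tangent plane there. So either $\theta=0$ and $P=Q=0$, or $\langle dx,\tau\rangle=0$ and $\psi=\varphi_0=0$. This proves \eqref{eq:cutM}. The same argument applied to $\varphi_0=\cos\theta\,\varphi_0+(1-\cos\theta)\varphi_0$ proves \eqref{eq:cutA}.
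\end{proof}

For $c>0$ we define the \emph{gain} of a cut by
\[
G_c(Z)=M(Z)-M(Z')-c\big(A(Z)-A(Z')\big).
\]
Since $\Ric\le0$ on $\Omega$, Proposition \ref{prop:cut} gives
\begin{equation}\label{eq:gain}
G_c(Z)\ge\int_D(2K_f-c\Delta f)+\int_{\Nor Z|_D}\Big(P\psi+\big(Q\,b(T,T)-c(1-\cos\theta)\big)\varphi_0\Big).
\end{equation}
If the level sets have positive principal curvatures $k_1,k_2$, then $2K_f>c\Delta f$ is equivalent to $1/k_1+1/k_2<2/c$.

\begin{lemma}\label{lem:pointwise}
In Proposition \ref{prop:cut}, suppose that $(U,f)$ is a $\lambda$-cutter with $2K_f\ge c\Delta f$. Suppose also that $\kappa_1\ge\mu$ on $\Nor Z|_D$, where $\mu\le\lambda$ and $\lambda+\mu\ge c$. Then $G_c(Z)\ge0$.
\end{lemma}

\begin{proof}
By \eqref{eq:PQ}, $P\mu+Q\lambda\ge\frac12(P+Q)(\lambda+\mu)\ge c(1-\cos\theta)$. Now use \eqref{eq:psi} and \eqref{eq:gain}.
\end{proof}

\section{Cuts at faces and at edges}\label{sec:local}

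Lemma \ref{lem:pointwise} needs a good lower bound on the curvature of $Z$. We now treat two situations where only the bound $\kappa_1\ge-\Lambda$ is available. In this section $Z\subset\Omega$ has reach at least $R$, and $c\ge32C_0R$.

\begin{definition}
Let $U$ be a ball centered at $x\in Z$. We say that $(U,f_0)$ \emph{exposes} $x$ if $f_0(x)=0$ and $f_0<0$ on $(Z\cap\bar U)\setminus\{x\}$. We call $x$ \emph{$c$-removable} if some $(U,f_0)$ exposes $x$ and the following holds for all small $\eps>0$. The pair $(U,f_0+\eps)$ is a $\frac c2$-cutter for $Z$, it satisfies condition (ii) of Lemma \ref{lem:reach}, and $G_c(Z)>0$.
\end{definition}

In both proofs below we work in normal coordinates at $x$ and regard normals as covectors. Then \eqref{eq:reach} reads
\begin{equation}\label{eq:reachchart}
\nu(z-y)\le C|z-y|^2\qquad\text{for }(y,\nu)\in\Nor Z\text{ and }z\in Z,\text{ with }y,z\text{ near }x .
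\end{equation}

\subsection{Faces}

\begin{lemma}\label{lem:face}
Let $S$ be a smooth surface through $x\in Z$ with unit normal $n$. Suppose that near $x$ the set $Z$ lies on the side of $S$ opposite to $n$, that $\Nor_xZ=[0,\infty)n$, and that $Z\cap S$ has density one in $S$ at $x$. If the principal curvatures $k_i$ of $S$ at $x$ are positive and $1/k_1+1/k_2<2/c$, then $x$ is $c$-removable.
\end{lemma}

\begin{proof}
For small $\eta>0$, let $f_0$ be the signed distance from a surface tangent to $S$ at $x$, with second fundamental form $\II_S-\eta g$ there. On a small ball $U$, condition (C2) holds with $\lambda=c/2$, and $2K_{f_0}-c\Delta f_0\ge\beta$ for some $\beta>0$ independent of $\eta$.

Write points of $Z$ near $x$ as $y=\exp_{y_0}(-tn)$ with $y_0\in S$ and depth $t\ge0$. Then
\[
f_0(y)=-(1+o(1))\big(\tfrac12\eta|y_0|^2+t\big).
\]
So $(U,f_0)$ exposes $x$ if $U$ is small. Put $\eps=\eta\rho^2/2$ and let $\rho\to0$. The closed cap lies in the region $\mathcal R=\{|y_0|\le2\rho,\ t\le3\eps\}$.

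By the density assumption there is $\sigma=o(\rho)$, with $\sigma\ge\rho^{3/2}$, such that each point of $S$ within $3\rho$ of $x$ lies within $\sigma$ of $Z\cap S$. Let $(y,\nu)\in\Nor Z|_{\mathcal R}$. Since $\Nor Z$ is closed, $\nu=n+o(1)$. Let $\nu^\top$ be the restriction of $\nu$ to $T_{y_0}S$. Move from $y_0$ a distance $3\sigma$ along $S$ in the direction of $\nu^\top$, and apply \eqref{eq:reachchart} to a point $z\in Z\cap S$ within $\sigma$ of the result. This gives
\[
\tfrac12t+\sigma|\nu^\top|\le C\sigma^2 .
\]
Hence $t=o(\eps)$ and $|\nu^\top|=o(\rho)$. It follows that $\theta\le3\eta\rho$ over the closed cap. In particular (C1) and (ii) hold.

We have also shown that the part of $\mathcal R$ below a certain depth $o(\eps)$ contains no boundary point of $Z$. This part lies in $Z$. Otherwise $\exp_x(-\eps n)$ would lie outside $Z$. Its nearest point in $Z$ would have normal $n+o(1)$, and so would be a boundary point in $\mathcal R$ of depth at least $\eps$.

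Therefore $\Vol D=(\frac\pi4+o(1))\eta\rho^4$. The last integrand in \eqref{eq:gain} is at least $-C\theta^2\varphi_0$. By Proposition \ref{prop:reach}(4),
\[
G_c(Z)\ge\tfrac12\beta\eta\rho^4-C\eta^2\rho^4,
\]
with $C$ independent of $\eta$. This is positive if $\eta$ is small.
\end{proof}

\subsection{Edges}

\begin{lemma}\label{lem:edge}
Let $\gamma$ be a unit speed $C^2$ curve with $\gamma(0)=x$. Let $I\subset\R$ contain $0$ and have density one there, with $\gamma(I)\subset Z$. Suppose that for $s\in I$ the unit normals of $Z$ at $\gamma(s)$ are perpendicular to $\gamma'(s)$, and that they converge in Hausdorff distance to the unit normals at $x$ as $s\to0$. Suppose that the unit normals at $x$ form an arc of length $2\vartheta\in(0,\pi]$ with midpoint $n$. Put $k=-\langle\nabla_{\gamma'}\gamma'(0),n\rangle$. If
\[
2k\sin\vartheta>c\,\vartheta,
\]
then $x$ is $c$-removable.
\end{lemma}

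\begin{proof}
The hypothesis implies $k>c/2$ and $k\vartheta\sin\vartheta>c\vartheta^2/2\ge c(1-\cos\vartheta)$. So we can fix $\eta_0\in(0,1)$ and $L,\beta>0$ with
\begin{equation}\label{eq:margin}
\frac1{k-\eta_0}+\frac1L<\frac2c,\qquad (k-\eta_0)\vartheta\sin\vartheta-c(1-\cos\vartheta)\ge\beta .
\end{equation}
We will choose small parameters $\delta$, $\eta\le\eta_0$ and $\rho$, in this order. Constants $C$ are independent of all three, and $o(\cdot)$ refers to the limit at $x$ with $\delta$ and $\eta$ fixed.

Let $f_0$ be the signed distance from a surface through $x$ with normal $n$, whose principal curvatures at $x$ are $k-\eta$ along $\gamma'(0)$ and $L$ across it. On a small ball $U$, condition (C2) holds with $\lambda=c/2$, and $2K_{f_0}\ge c\Delta f_0$. Moreover $(f_0\circ\gamma)''(0)=-\eta$. Put $\eps=\eta\rho^2/2$ and $f=f_0+\eps$.

\textbf{Step 1: The position of the cap.}
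Write points near $x$ as $y=\gamma(s)+w$ with $w\in\gamma'(0)^\perp$. Let
\[
W=\{w\in\gamma'(0)^\perp:\nu(w)\le0\text{ for all }\nu\in\Nor_xZ\}.
\]
This is a wedge, or a ray if $\vartheta=\pi/2$. On $W$ we have $n(w)\le-\sin\vartheta\,|w|$.

Let $y\in Z$, and choose $s'\in I$ with $|s-s'|=o(|s|)$. Apply \eqref{eq:reachchart} to the normals at $\gamma(s')$, which annihilate $\gamma'(s')$. Since these normals converge to those at $x$, we get $\nu(w)\le o(|w|+s^2)$ uniformly over unit vectors $\nu\in\Nor_xZ$. That is,
\begin{equation}\label{eq:wedge}
\dist(w,W)=o(|w|+s^2).
\end{equation}
Consequently
\begin{equation}\label{eq:f0}
f_0(y)=-\tfrac12\eta s^2+n(w)+o(|w|+s^2)\le-(1-o(1))\big(\tfrac12\eta s^2+\sin\vartheta\,|w|\big).
\end{equation}
So $(U,f_0)$ exposes $x$ if $U$ is small, and the closed cap lies in $\{|s|\le2\rho,\ |w|\le C\eps\}$.

\textbf{Step 2: The normals over the cap.}
Let $|s_1|\le3\rho$. There are $s_\pm\in I$ with $s_-\le s_1\le s_+$ and $s_+-s_-=o(\rho)$. The point $\gamma(s_1)$ lies within $o(\rho^2)$ of the segment joining $\gamma(s_\pm)$. Applying \eqref{eq:reachchart} to both endpoints, we get
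\begin{equation}\label{eq:curve}
\nu(\gamma(s_1)-y)\le C|\gamma(s_1)-y|^2+o(\eps)\qquad\text{for all }(y,\nu)\in\Nor Z|_U .
\end{equation}
Now let $y=\gamma(s)+w$ lie in the closed cap. Taking $s_1=s$ and $s_1=s\pm\sqrt\eps$ gives
\begin{equation}\label{eq:normals}
\nu(w)\ge-o(\eps),\qquad|\nu(\gamma'(s))|\le C\sqrt\eps .
\end{equation}
Since $\Nor Z$ is closed, $\nu$ lies within $o(1)$ of a unit normal at $x$. Thus $\theta\le\vartheta+o(1)\le\pi/2+o(1)$, so (C1) and (ii) hold.

Suppose in addition that $|w|\ge\delta\eps/2$. By \eqref{eq:wedge} and \eqref{eq:normals}, any limit $(\bar\nu,\bar w)$ of $(\nu,w/|w|)$ as $\rho\to0$ satisfies $\bar\nu\in\Nor_xZ$, $\bar w\in W$ and $\bar\nu(\bar w)\ge0$. A normal in the interior of the arc is negative on $W\setminus\{0\}$, so $\bar\nu$ is an endpoint of the arc. We may choose the sign of $T$ freely, since $\II(T,T)$ and $b(T,T)$ do not depend on it. We conclude that
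\begin{equation}\label{eq:sides}
\theta=\vartheta+o(1),\quad T=\gamma'(0)+o(1),\quad b(T,T)=k-\eta+o(1)\qquad\text{where }|w|\ge\delta\eps/2 .
\end{equation}

\textbf{Step 3: The area of the cap.}
Let $\zeta_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
\zeta=\zeta_0\Big(-\frac{f_0+\frac12\eta s^2}{\delta\eps}\Big).
\]
By \eqref{eq:wedge} and \eqref{eq:f0}, points of $D$ with $\zeta>0$ have $|w|\ge\delta\eps/2$, and those with $\zeta<1$ have $|w|\le C\delta\eps$. In the rest of the proof, forms are integrated over $\Nor Z|_D$. Cover $D$ by balls of radius $\eps$, and cover $D\cap\{\zeta<1\}$ by balls of radius $\delta\eps$. Proposition \ref{prop:reach}(4) gives
\begin{equation}\label{eq:upper}
\int\varphi_0\le C\rho\eps,\qquad\int(1-\zeta)\varphi_0\le C\delta\rho\eps .
\end{equation}

For a lower bound, consider the strip of points $z=\gamma(s)-tn$ with $|s|\le\rho$ and $0\le t\le\eps$. If $z\notin Z$, let $y$ be its nearest point in $Z$, and let $\nu$ be the corresponding normal. Then $|z-y|=o(\rho)$ and $\nu(n)\ge\cos\vartheta-o(1)\ge-o(1)$. By \eqref{eq:curve},
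\[
\tfrac12|z-y|\le\nu(z-y)=\nu(\gamma(s)-y)-t\,\nu(n)\le o(\eps).
\]
So the nearest point projection, which is continuous, moves the strip by $o(\eps)$. On the strip, $f=\eps-\frac12\eta s^2-t+o(\eps)$. By a degree argument, the image of $D$ under $y\mapsto(s,f)$ contains the rectangle $[-\frac\rho2,\frac\rho2]\times[\frac\eps4,\frac\eps2]$. Each fiber over this rectangle leaves the closed cap, so it meets $\partial Z\cap D$. Near $x$ the map is $(1+o(1))$-Lipschitz. Hence $\int\varphi_0\ge\rho\eps/5$. If $\delta$ is small, \eqref{eq:upper} then gives
\begin{equation}\label{eq:lower}
\int\zeta\varphi_0\ge\rho\eps/6 .
\end{equation}

\textbf{Step 4: Cancellation between the two faces.}
Let $e$ be the unit $C^1$ vector field obtained by projecting $\gamma'(s)$ to $X^\perp$ and normalizing. Let $\xi=(\nu-\cos\theta\,X)/\sin\theta$. On a smooth surface, $\xi$ is the unit normal of the level curve of $f$ inside the level surface. Since $e\perp X$,
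\[
\sin\theta\;T\langle\xi,e\rangle=\langle T,e\rangle\big(\II(T,T)-\cos\theta\,b(T,T)\big)+\sin\theta\,\langle\xi,\nabla_Te\rangle .
\]
Also $df\wedge du=\pm\sin\theta\,(Tu)\,dA$ for any function $u$. As in Proposition \ref{prop:cut}, the resulting identity of forms extends to the tangent planes of $\Nor Z$.

By Step 2, the support of $\zeta$ in $\Nor Z|_D$ splits into two separated pieces, one for each endpoint of the arc. The sign $\pm$ is constant on each piece. Apply Stokes' theorem to $\zeta\langle\xi,e\rangle\,df$ on each of them. There is no boundary term at $\{f=0\}$. Indeed, we may insert a smooth function of $f$ that increases to $1_{\{f>0\}}$, and its differential does not appear. We obtain
\begin{equation}\label{eq:stokes}
\int\zeta\langle T,e\rangle\big(\psi-\cos\theta\,b(T,T)\varphi_0\big)
=-\int\sin\theta\,\langle\xi,e\rangle(T\zeta)\,\varphi_0-\int\zeta\sin\theta\,\langle\xi,\nabla_Te\rangle\,\varphi_0 .
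\end{equation}

On $D$ we have $|\langle X,\gamma'(s)\rangle|\le C\eta\rho\le C\sqrt\eps$. With \eqref{eq:normals} this gives $|\sin\theta\,\langle\xi,e\rangle|=|\langle\nu,e\rangle|\le C\sqrt\eps$. Derivatives of $\zeta$ along the level sets of $f$ are bounded by $C/(\delta\rho)$. So the first integral on the right of \eqref{eq:stokes} is at most $C\delta^{-1}\sqrt\eta\,\rho\eps$ in absolute value.

For the second integral, choose a smooth vector field $Y\perp X$ whose value at $x$ is the projection of $\nabla_ee$ to $X^\perp$. By \eqref{eq:sides}, $\sin\theta\,\langle\xi,\nabla_Te\rangle=\langle\nu,Y\rangle+o(1)$ where $\zeta>0$. Since $Y$ is tangent to the level sets of $f$, Proposition \ref{prop:reach}(2) gives
\[
\int\zeta\langle\nu,Y\rangle\varphi_0=\int_D\Div(\zeta Y)=O\Big(\frac{\Vol D}{\delta\rho}\Big)=O\Big(\frac{\eps^2}\delta\Big)=o(\rho\eps).
\]
Combining these estimates with \eqref{eq:sides}, we find
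\begin{equation}\label{eq:avg}
\int\zeta\langle T,e\rangle\psi\ge(k-\eta)\cos\vartheta\int\zeta\varphi_0-\Big(C\frac{\sqrt\eta}\delta+o(1)\Big)\rho\eps .
\end{equation}

\textbf{Step 5: The gain.}
The form $\psi+\Lambda\varphi_0$ is nonnegative, and $P(\theta)\ge(P(\vartheta)-o(1))\,\zeta\langle T,e\rangle$ by \eqref{eq:sides}. Hence
\[
\int P(\theta)(\psi+\Lambda\varphi_0)\ge(P(\vartheta)-o(1))\int\zeta\langle T,e\rangle(\psi+\Lambda\varphi_0).
\]
Insert this and \eqref{eq:avg} into \eqref{eq:gain}. Use \eqref{eq:sides}, \eqref{eq:upper} and the identity $P\cos\vartheta+Q=\vartheta\sin\vartheta$. The result is
\[
G_c(Z)\ge\big((k-\eta)\vartheta\sin\vartheta-c(1-\cos\vartheta)\big)\int\zeta\varphi_0-\Big(C\delta+C\frac{\sqrt\eta}\delta+o(1)\Big)\rho\eps .
\]
By \eqref{eq:margin} and \eqref{eq:lower}, the first term is at least $\beta\rho\eps/6$. Choosing $\delta$ and then $\eta$ small, we get $G_c(Z)>0$ for all small $\rho$.
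\end{proof}

\section*{Part II. The Minkowski inequalities}

\section{The inequality for mean convex domains}\label{sec:main}

Let $\Omega$ be as in Theorem \ref{thm:main}. By extending the metric, we regard $\Omega$ as a domain in a closed oriented manifold $N$. No curvature condition is needed outside $\Omega$.

\subsection{Finitely many cuts}

Suppose that $\Omega=Z_0\supset Z_1\supset\dots\supset Z_j$ all have reach at least $R$, and that $Z_i$ is obtained from $Z_{i-1}$ by a $\lambda_i$-cutter $(U_i,f_i)$. The \emph{faces} are the compact sets
\[
F_0=\Sigma,\qquad F_i=Z_{i-1}\cap U_i\cap\{f_i=0\}\quad(i\ge1).
\]
Each $F_i$ lies in a smooth mean convex surface $S_i$ with outward normal $n_i$.

\begin{lemma}\label{lem:finite}
We have $\varphi_1\ge0$ on $\Nor Z_j$. Moreover, let $\mu>0$, and let $U$ be a ball of radius less than $R/2$ whose closure meets only faces $F_i$ with $i\ge1$ and $\lambda_i\ge\mu$. Then $Z_j\cap\bar U$ is geodesically convex, and $\kappa_1\ge\mu$ on $\Nor Z_j|_U$.
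\end{lemma}

\begin{proof}
Near any of its points $x$, the set $Z_j$ is the intersection of the inner sides of those $S_i$ with $x\in F_i$. By induction, using (C1) and Proposition \ref{prop:reach}(7), $\Nor_xZ_j$ is the convex cone generated by the corresponding vectors $n_i(x)$, and it contains no line.

Where $\kappa_2=\infty$, the density of $\varphi_1$ is $\cos\alpha_1\ge0$. Now consider the points of $\Nor Z_j|_{F_i}$ with $\kappa_2<\infty$. At almost all of them, the projection $\nu^\perp$ of the tangent plane is tangent to $S_i$, so $\nu=\pm n_i$. Since the normal cone contains no line, $\nu=n_i$. By locality, the $\kappa$'s are almost everywhere the principal curvatures of $S_i$. So $\varphi_1\ge0$.

The set $Z_j\cap\bar U$ is compact, connected and locally convex. A shortest path in it is a geodesic of $N$ contained in $\bar U$, so the set is convex. Finally, a unit normal at $x\in U$ has the form $\nu=\sum t_in_i$ with $t_i\ge0$ and $\sum t_i\ge1$. Hence $\langle\nu,\log_xy\rangle\le-\frac\mu2d(x,y)^2+o(d(x,y)^2)$ for $y\in Z_j$, and Proposition \ref{prop:reach}(5) applies.
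\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put
\[
m(t)=\max\{8\pi\chi(\Sigma)t-2at^2,\,0\}^{1/2},
\]
and suppose for contradiction that $\delta_0=m(A(\Omega))-M(\Omega)>0$. If $0<t\le A(\Omega)$ and $m(t)\ge\delta_0$, then $m$ is smooth near $t$, and
\begin{equation}\label{eq:m}
m(t)m'(t)=4\pi\chi(\Sigma)-2at,\qquad m'(t)\ge\frac{m(t)}{2t}\ge\frac{\delta_0}{2A(\Omega)} .
\end{equation}
Fix $R\le R_0$ such that $\Omega$ has reach at least $R$ and $32C_0R\le\delta_0/(2A(\Omega))$.

\textbf{Step 1: A sequence of cuts.}
We construct sets $\Omega=Z_0\supset Z_1\supset\cdots$ by successive cuts, in such a way that
\begin{equation}\label{eq:class}
Z_j\text{ has reach at least }R,\qquad Z_j\simeq\Omega,\qquad M(Z_j)\le m(A(Z_j))-\delta_0 .
\end{equation}
Here $\simeq$ denotes homotopy equivalence. By Lemma \ref{lem:finite} we have $M(Z_j)\ge0$, so \eqref{eq:m} applies at $t=A(Z_j)$.

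Call a cut of $Z_j$ \emph{admissible} if it is made by a $\lambda$-cutter with $\lambda\ge\frac12m'(A(Z_j))$, and its result again satisfies \eqref{eq:class}. We also allow the trivial cut, which removes nothing and has an empty face. Choose $Z_{j+1}$ among the results of admissible cuts so that its Hausdorff distance from $Z_j$ is at least half of the supremum over all of them.

The sets $Z_j$ converge to $Z=\bigcap_jZ_j$, so these suprema tend to zero. We will reach a contradiction by finding a single cutter $(U,f)$ that is admissible for all large $j$ and has $f>0$ at some point of $Z\cap U$.

\textbf{Step 2: The limit.}
By Proposition \ref{prop:reach}(3), $Z$ satisfies \eqref{eq:class}, and $\varphi_1\ge0$ on $\Nor Z$. In particular $m(A(Z))\ge\delta_0$, so $A(Z)>0$. Since $Z$ is connected, it has no isolated point.

Put $c_0=m'(A(Z))$. We have $\chi(Z)=\chi(\Omega)=\frac12\chi(\Sigma)$. So Proposition \ref{prop:reach}(2) and \eqref{eq:m} give
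\[
2\int_{\Nor Z}\varphi_2\ge4\pi\chi(\Sigma)-2aA(Z)=c_0\,m(A(Z))>c_0M(Z).
\]
For small $\epsilon_0\in(0,c_0/2)$, put
\[
c=c_0+4\epsilon_0,\qquad c_1=c_0+\epsilon_0,\qquad\mu=\tfrac12c_0-\epsilon_0 .
\]
Then $c\ge32C_0R$ and $\frac c2+\mu=c_1$. We fix $\epsilon_0$ so small that
\begin{equation}\label{eq:excess}
\int_{\Nor Z}(2\varphi_2-c\varphi_1)>0 .
\end{equation}
Since $m'(A(Z_j))\to c_0$, there is $J$ such that $\lambda_i\ge\mu$ for all $i>J$. Let $F=F_0\cup\dots\cup F_J$.

\medskip
\noindent\textbf{Claim.} \emph{Some $(U,f_0)$ exposes a point $x\in Z$ and has the following property. For each small $\eps>0$ and all large $j$, the pair $(U,f_0+\eps)$ is a $\lambda$-cutter for $Z_j$ with $\lambda\ge c/2$, Lemma \ref{lem:reach} applies to it, and $G_{c_1}(Z_j)\ge0$.}
\medskip

The Claim finishes the proof. Indeed, the cap of $Z_j$ has arbitrarily small diameter when $\eps$ is small and $j$ is large. By \eqref{eq:cutA} and Proposition \ref{prop:reach}(4), both $A(Z_j)$ and $A(Z_j')$ then lie in an interval about $A(Z)$ on which $m'\le c_1$. So
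\[
m(A(Z_j))-m(A(Z_j'))\le c_1\big(A(Z_j)-A(Z_j')\big)\le M(Z_j)-M(Z_j').
\]
Also $\lambda\ge c/2\ge\frac12m'(A(Z_j))$. Hence the cut is admissible for all large $j$, which contradicts Step 1.

\textbf{Step 3: Proof of the Claim.}
We make two observations. First, since $\Nor Z_j\to\Nor Z$, conditions (C1) and (ii) pass from $Z$ to $Z_j$ for large $j$. Second, the Claim holds if $Z$ has a $c$-removable point. In that case $Z_j'$ decreases to $Z'$, so $G_{c_1}(Z_j)\ge G_c(Z_j)\to G_c(Z)>0$.

Let $\mathcal B\subset\Nor Z$ be the set where $2\varphi_2>c\varphi_1$. Since $\varphi_1\ge0$, almost every point of $\mathcal B$ satisfies
\[
\kappa_1,\kappa_2\in(c/2,\infty],\qquad1/\kappa_1+1/\kappa_2<2/c .
\]

\emph{Case 1: $\mathcal B$ has positive measure over $Z\setminus F$.}
Pick such a point $(x,\nu)$, and choose finite $k_i\in(c/2,\kappa_i)$ with $1/k_1+1/k_2<2/c$. Let $f_0$ be the signed distance from the surface $S_0$ in Proposition \ref{prop:reach}(5). If $U$ is a small ball about $x$, then $\bar U\cap F=\emptyset$, the pair $(U,f_0)$ exposes $x$, condition (C2) holds with $\lambda=c/2$, and $2K_{f_0}\ge c\Delta f_0$. By Lemma \ref{lem:finite} all the sets $Z_j\cap\bar U$ are convex, and hence so is $Z\cap\bar U$.

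If $-\nu$ were a normal at $x$, convexity would give $\langle\nu,\log_xy\rangle\ge0$ on $Z\cap U$. Then (C2) would make $x$ an isolated point. So $-\nu\notin\Nor_xZ$, and (C1) holds for small $\eps$. Now Lemma \ref{lem:reach}(i) applies to $Z_j$. Since $\frac c2+\mu=c_1$, Lemmas \ref{lem:finite} and \ref{lem:pointwise} give $G_{c_1}(Z_j)\ge0$.

\emph{Case 2: $\kappa_1=\kappa_2=\infty$ on a set of positive measure.}
Pick such a point $(x,\nu)$. By Proposition \ref{prop:reach}(5) we can expose $x$ by a pair $(U,f_0)$ that satisfies (C2) with $\lambda=c+8/R$. If $-\nu$ were a normal at $x$, then \eqref{eq:reach} and (C2) would make $x$ isolated. So (C1) holds for small $\eps$. Condition (ii) is automatic for this $\lambda$. Lemma \ref{lem:pointwise}, with $-\Lambda$ in place of $\mu$, gives $G_{c_1}(Z_j)\ge0$.

\emph{Case 3: $\mathcal B$ has positive measure over $\{x\in F:\dim\Nor_xZ=1\}$.}
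The same then holds with $F$ replaced by one face $F_i$. Near each $x\in Z\cap F_i$, the set $Z$ lies on the inner side of $S_i$. So $n_i\in\Nor_xZ$, and the normals in question are $\pm n_i$. By locality, their generalized curvatures are almost everywhere those of $S_i$ with respect to $\pm n_i$. Since $S_i$ is mean convex, the sign is $+$ almost everywhere on $\mathcal B$.

We obtain a subset of $Z\cap S_i$ of positive area on which $\dim\Nor_xZ=1$ and $S_i$ satisfies the curvature hypothesis of Lemma \ref{lem:face}. At almost all of its points $-n_i$ is not a normal, because $\varphi_1$ would be negative there. By Lemma \ref{lem:face}, almost every point of this subset is $c$-removable.

\emph{Case 4: none of the previous cases occurs.}
Let $E=\{x\in Z\cap F:\dim\Nor_xZ\ge2\}$. By \eqref{eq:excess},
\[
\int_{\Nor Z|_E}(2\varphi_2-c\varphi_1)>0 .
\]
The part of $\Nor Z$ over an $\cH^1$-null set has measure zero. Indeed, Fubini's theorem and the area formula for curves show that the projection to $N$ has zero differential almost everywhere on that part. This means $\kappa_1=\kappa_2=\infty$, and Case 2 does not occur.

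By Proposition \ref{prop:reach}(6) and Lusin's theorem, $E$ is, up to an $\cH^1$-null set, a countable disjoint union of subsets of $C^2$ curves, on each of which the set of unit normals varies continuously. At a density point of such a subset of a curve $\gamma$, all normals are perpendicular to $\gamma'$. The unit normals there form either the whole normal circle or an arc of length $2\vartheta\in(0,\pi]$.

Over these points $\Nor Z$ lies in the unit normal bundle of $\gamma$. Let $\phi$ be the angle on the normal circle. By locality,
\[
\varphi_1=ds\,d\phi,\qquad\varphi_2=-\langle\nabla_{\gamma'}\gamma',\nu\rangle\,ds\,d\phi .
\]
So the fiber integral of $2\varphi_2-c\varphi_1$ is $-2\pi c$ for a whole circle. For an arc it is $4k\sin\vartheta-2c\vartheta$, with $k$ as in Lemma \ref{lem:edge}. Hence $2k\sin\vartheta>c\vartheta$ at some density point, and that point is $c$-removable by Lemma \ref{lem:edge}.

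This proves the Claim and Theorem \ref{thm:main}. \qed

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
The inequality is Theorem \ref{thm:main} for the domain $\Omega$ bounded by $\Sigma$. If $\Omega$ is a Euclidean ball, then $a=0$ and equality holds.

Conversely, suppose that $M(\Omega)=m(A(\Omega))$, and let $c=m'(A(\Omega))$. On the open set $\{K>0\}$ we have $H>0$, so small variations supported there preserve mean convexity. By Theorem \ref{thm:main}, $\Sigma$ minimizes $M-m(A)$ among these variations. Then \eqref{eq:variation} gives $2K-cH=\Ric(\nu,\nu)\le0$ on $\{K>0\}$. Elsewhere $2K\le0\le cH$. On the other hand, Gauss--Bonnet gives
\[
\int_\Sigma2K\ge8\pi-2aA(\Omega)=cM(\Omega).
\]
So $2K=cH$ everywhere. Since $H^2\ge4K$, at each point either $H=0$ or $H\ge2c$. As $\Sigma$ is connected and $M(\Omega)>0$, we get $H\ge2c$ and $K>0$ everywhere. Thus $\Sigma$ is strictly convex. By the equality case of \eqref{eq:GS}, proved in \cite{GS23}, $\Omega$ is a Euclidean ball.
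\end{proof}

\section{Enclosing a domain by mean convex spheres}\label{sec:hull}

We deduce Theorem \ref{thm:hull} from the next proposition. Mean convex hulls play a similar role in the Euclidean argument of \cite{FM26}. We use outermost minimal surfaces of a conformal metric, which have the advantage of being smooth.

\begin{proposition}\label{prop:enclose}
Let $\Omega$ be a compact smooth domain in a Cartan--Hadamard $3$-manifold, and let $\eps>0$. There is a compact smooth domain $E\supset\Omega$, each of whose components is bounded by a mean convex sphere, such that
\[
M(E)\le\int_{\partial\Omega}H_++\eps .
\]
\end{proposition}

We need two known results.
\begin{itemize}
\item[(a)] (\cite[Lemma 4.1]{HI01}, based on \cite{MSY82}.) Consider a complete asymptotically flat metric on $\R^3$, with no curvature condition. Let $E$ be the closure of the union of all closed immersed minimal surfaces, together with the bounded components of its complement. Then $\partial E$ is a finite disjoint union of embedded minimal spheres, and it minimizes area in its homology class in $\R^3\setminus\operatorname{Int}E$.
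\item[(b)] (\cite{RST10}.) A closed two-sided stable minimal surface in a complete $3$-manifold with $|\sec|\le\Lambda_1$ satisfies $|\II|\le C\sqrt{\Lambda_1}$, with a universal constant $C$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:enclose}]
Let $d$ be the signed distance from $\Sigma=\partial\Omega$, positive outside $\Omega$. Choose a smooth function $h>H_+$ on $\Sigma$ with $\int_\Sigma h<\int_\Sigma H_++\eps$, and extend it to be constant along normal geodesics. Let $\varrho$ be a smooth convex function with $\varrho'(0)=-1$ and $\varrho=0$ on $[1,\infty)$. Then $0\le\varrho\le-\varrho'\le1$ on $[0,1]$. For small $\delta>0$, set
\[
u=\tfrac12\,\delta\,h\,\varrho(d/\delta)\quad\text{outside }\Omega .
\]
Extend $u$ smoothly into $\Omega$ with $|u|\le C\delta$, $|\nabla u|\le C$ and $|\nabla^2u|\le C/\delta$. Let $\tilde g=e^{2u}g$.

Outside a large ball, write the metric in polar coordinates as $dr^2+g_r$. Modify $g_r$ for large $r$ so that the metric is Euclidean near infinity and the area form of $g_r$ is still strictly increasing. The coordinate spheres remain strictly mean convex, so closed minimal surfaces do not enter the modified region. The resulting metric $\tilde g$ has $|\sec|\le C/\delta$.

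The mean curvature of a surface in the metric $\tilde g$ is $e^{-u}(H+2\partial_\nu u)$. On $\Sigma$ this equals $e^{-u}(H-h)<0$. So $\Sigma$ is a barrier, and minimizing $\tilde g$-perimeter among bounded sets containing $\Omega$ gives a closed minimal surface enclosing $\Omega$. Hence the set $E$ from (a) contains $\Omega$. Its boundary minimizes area on one side and is therefore stable. By (b), $|\II|\le C\delta^{-1/2}$ on $\partial E$, in either metric. In the metric $g$, the mean curvature of $\partial E$ vanishes where $d\ge\delta$, and elsewhere it is
\begin{equation}\label{eq:HE}
H=-h\,\varrho'(d/\delta)\langle\nabla d,\nu\rangle-\delta\,\varrho(d/\delta)\langle\nabla h,\nu\rangle .
\end{equation}

Let $y\in\partial E$ with $d(y)\le\delta$. Near $y$, the function $d|_{\partial E}$ is nonnegative and has Hessian bounded by $C\delta^{-1/2}$. So its gradient at $y$ is at most $C\delta^{1/4}$. It follows that the sheet of $\partial E$ through $y$ contains a normal graph of height at most $C\delta$ over a disc of radius $\delta^{3/4}$ in $\Sigma$. Also $\langle\nabla d,\nu\rangle=\pm1+o(1)$ at $y$, uniformly as $\delta\to0$.

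The minus sign cannot occur. If it did, we could add to $E$ the region between the graph and $\Sigma$. This removes boundary area at least $(\pi-o(1))\delta^{3/2}$ and adds at most $C\delta^{7/4}$, contradicting (a).

So $\langle\nabla d,\nu\rangle=1-o(1)$ on $\partial E\cap\{d\le\delta\}$. Since $\min h>0$ and $\varrho\le-\varrho'$, formula \eqref{eq:HE} gives $0\le H\le h+C\delta$ there for small $\delta$. Moreover, an outward normal segment of length $\delta$ from $\Sigma$ can only leave $E$, so it meets $\partial E$ at most once. Therefore $M(E)\le(1+o(1))\int_\Sigma h$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
The function $m(t)=\sqrt{16\pi t-2at^2}$ is increasing. It is subadditive because $m(t)/t$ is decreasing. Let $E_1,\dots,E_l$ be the components of the domain $E$ from Proposition \ref{prop:enclose}. By Theorem \ref{thm:sphere},
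\[
\int_{\partial\Omega}H_++\eps\ge\sum_iM(E_i)\ge\sum_im(A(E_i))\ge m(A(E))\ge m(A^*(\Omega)).
\]
Now let $\eps\to0$.
\end{proof}

\appendix

\section{Standard facts on sets of positive reach}\label{app}

We explain Proposition \ref{prop:reach}. By \eqref{eq:reach}, the set $Z$ has locally positive Euclidean reach in every coordinate chart; see also \cite{Ban82}. Its normal cones, viewed as sets of covectors, do not depend on the metric. So the Euclidean theory of \cite{Fed59,Zah86,RZ19} applies. Statement (7) is contained in \cite[Theorem 4.10]{Fed59}, and (6) is a special case of the main theorem of \cite{MS19}.

For $0<r<R$, the parallel set $Z_r=\{\dist(\cdot,Z)\le r\}$ has $C^{1,1}$ boundary and deformation retracts onto $Z$. The map $(x,\nu)\mapsto\exp_xr\nu$ is a bi-Lipschitz map from $\Nor Z$ onto $\partial Z_r$. The description of the tangent planes in (1) is due to Z\"ahle \cite{Zah86}. In normal coordinates centered at $x$, the Riemannian and Euclidean values of $\kappa_i(x,\nu)$ agree.

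For (2), apply the divergence theorem and the Gauss--Bonnet theorem to $Z_r$, use $\chi(\partial Z_r)=2\chi(Z)$, and let $r\to0$.

For (3), closedness of the class follows as in \cite[Theorem 4.13]{Fed59}. For fixed $r$, the surfaces $\partial(Z_j)_r$ converge to $\partial Z_r$ in $C^1$, with uniformly Lipschitz normals. So $(Z_j)_r$ is homeomorphic to $Z_r$ for large $j$. The surfaces $\Nor Z_j$ are then parametrized over $\partial Z_r$ by uniformly Lipschitz maps that converge uniformly. This gives both kinds of convergence.

For (4), the area formula shows that $\varphi_0$ pushes forward to $\cH^2$ on $\partial Z$, with multiplicity one or two. If $t$ is small, each point of $\partial Z\cap B(y,t)$ is the nearest point in $Z$ to some point of $\partial B(y,2t)$. The nearest point projection is Lipschitz, so $\cH^2(\partial Z\cap B(y,t))\le Ct^2$.

For (5), use the Euclidean metric in normal coordinates at $x$, and take $r$ small. The surface $\partial Z_r$ is twice differentiable at $x+r\nu$, with principal curvatures $\kappa_i/(1+r\kappa_i)$. These exceed the principal curvatures $k_i/(1+rk_i)$ of the parallel surface of $S_0$. Let $f_0$ be the Euclidean signed distance from $S_0$. Then $f_0<r$ on $Z_r\setminus\{x+r\nu\}$ near $x+r\nu$. For $y\in Z\setminus\{x\}$ near $x$, this gives
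\[
f_0(y)+r=f_0\big(y+r\nabla f_0(y)\big)<r .
\]
So $y$ lies strictly on the inner side of $S_0$. For the converse, note that $Z$ lies locally inside a surface that is umbilic at $x$, with any prescribed curvature less than $\mu$. Comparing the two parallel surfaces at $x+r\nu$ gives $\kappa_1\ge\mu$. With \eqref{eq:reach}, this also gives the bound $\kappa_1\ge-\Lambda$ in (1).

\end{document}
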